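\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\bf Three-dimensional Navier-Stokes equations driven by space-time white noise as the scaling limit of a lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

We derive the 3D Navier-Stokes (NS) equation driven by space-time white noise from an interacting particle system. The particles perform weakly biased nearest neighbour random walks, collide on a common site with conservation of momentum, and branch critically. Particles at rest are slowly exchanged with a reservoir. The density is of order one, and the model contains no Gaussian noise, no mollifier and no Leray projection. For the gas started at rest we prove that the rescaled momentum field converges to the paracontrolled solution up to its explosion time, with no correction term. The main step is a second order Boltzmann-Gibbs principle which uses no invariant measure.

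\vspace{1mm}
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 60K35, 82C22, 35Q30}

\vspace{1mm}
\noindent{\footnotesize{\bf Keywords}: stochastic Navier-Stokes equation, space-time white noise, lattice gas, Boltzmann-Gibbs principle, paracontrolled distribution}

\section{Introduction}

In this paper we show that the 3D Navier-Stokes equation driven by space-time white noise describes the large scale behaviour of a gas of particles on a lattice. The equation is
\begin{equation}\label{NS}
du=\Big(\Delta u-\frac12P\dv(u\otimes u)\Big)dt+P\,dW,\qquad u(0)=0,
\end{equation}
on $\T^3=(\R/2\pi\mathbb Z)^3$, with the Leray projection $P$ and a cylindrical Wiener process $W$ on $L^2(\T^3;\R^3)$. The factor $1/2$ is the normalisation of \cite{ZZ14}.

Solutions of \eqref{NS} have regularity below $-1/2$, so $u\otimes u$ has no classical meaning. Zhu and Zhu \cite{ZZ15} constructed local solutions by regularity structures \cite{Hai14} and by paracontrolled distributions \cite{GIP15}. In \cite{ZZ14} they proved convergence of Galerkin and finite difference schemes, and found that an asymmetric scheme needs an additional drift. Global, non-unique solutions were obtained by convex integration in \cite{HZZ21}.

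The usual reason for studying \eqref{NS} is that forcing at the molecular level should look like white noise at the macroscopic level (see the introduction of \cite{HZZ21}). The approximations in \cite{ZZ14} do not test this, because they already contain the Gaussian noise, the projection and the quadratic flux. It is natural to ask whether all three can emerge from local rules for particles.

Lattice gases for the NS equation go back to \cite{FHP86}. The deterministic incompressible equation was derived from stochastic lattice gases in \cite{EMY96,QY98,BL08}. The equilibrium fluctuations of such gases in three dimensions are Gaussian \cite{BEM03}. Critical branching and voter dynamics are known to produce the linear heat equation with space-time white noise \cite{HS78,JL23}, and we borrow this mechanism. Among singular equations, the KPZ equation arises from short range systems in one dimension \cite{BG97,GJ14}. In two dimensions a linear singular equation arises from branching walks in a given random environment \cite{PR21}. The $\Phi^4_2$ and $\Phi^4_3$ equations arise from Ising models with a Kac interaction, whose range diverges \cite{MW17,GMW23}. To our knowledge, \eqref{NS} has not been derived from a particle system, and no nonlinear singular SPDE in three dimensions has been derived from a particle system with fixed density and fixed range of interaction.

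The first difficulty is that the collisions depend on products of occupation numbers at one site. In the units of \eqref{NS} these products have size $\eps^{-1}$, where $\eps$ is the mesh. They must be replaced by products of macroscopic fields with an error $o(1)$. Such a replacement is called a second order Boltzmann-Gibbs principle \cite{GJ14}, and its usual proof needs an explicit invariant measure. We do not have one. Instead we work scale by scale, in the spirit of \cite{Kup16}, and apply Dynkin's formula to products of at most four Littlewood-Paley blocks. This leaves terms which are linear in the field, like the drift corrections of \cite{ZZ14}. A reflection symmetry removes their effect on the momentum.

The second difficulty is the pressure, which is nonlocal. In our model it comes from a large bulk viscosity, as in the penalty method of \cite{Tem68}. The bulk viscosity diverges slowly, so the gas cannot be compared with \eqref{NS} at a polynomial rate. We compare it with a slightly compressible equation, through a stability estimate which is uniform in the bulk viscosity.

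\vskip.1in
\noindent\textbf{Framework and main result}

Let $\eps=2\pi/n$ with $n$ odd, and $\T_\eps=\eps\mathbb Z^3/2\pi\mathbb Z^3$. Each particle has a position $x\in\T_\eps$ and a velocity $v\in\cV=\{-1,0,1\}^3$. Let $\eta_v(x)$ be the number of particles at $x$ with velocity $v$. Set
$$w_v=4^{3-|v|^2}\in\{1,4,16,64\}.$$
Weights of this kind are standard in lattice Boltzmann schemes \cite{QHL92}. Fix $\zeta=\zeta_\eps$ with $\zeta\to\infty$ and $\zeta=\eps^{-o(1)}$, for example $\zeta=|\log\eps|$. The transitions are the following.

\begin{itemize}
\item[(i)] \emph{Motion.} A particle with velocity $v$ jumps from $x$ to $x+\eps e$, $e\in\{\pm e_1,\pm e_2,\pm e_3\}$, at rate $1+\frac12\sqrt\eps\,v\cdot e$.
\item[(ii)] \emph{Collisions.} Call $(v,v_*,v',v_*')\in\cV^4$ admissible if $v\ne v_*$, $v'\neq v_*'$ and $v+v_*=v'+v_*'$. For each admissible quadruple and each $x$, two particles at $x$ change their velocities from $v,v_*$ to $v',v_*'$ at rate $\eps\zeta\,\eta_v(x)\eta_{v_*}(x)/(w_vw_{v_*})$.
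\item[(iii)] \emph{Branching.} Each particle dies at rate $81$ and splits into two copies of itself at rate $81$.
\item[(iv)] \emph{Reservoir.} A particle with velocity $0$ is created at each site at rate $\eps w_0/\zeta$. Each particle with velocity $0$ is removed at rate $\eps/\zeta$.
\end{itemize}

Let $\eta(t)$ be this Markov chain with all rates multiplied by $\eps^{-2}$, started from $\eta_v(0,x)=w_v$. It does not explode, since the birth rates are at most linear. The rescaled momentum field is
$$u^\eps(t,x)=\frac1{108\sqrt\eps}\sum_{v\in\cV}v\,\eta_v(t,x),$$
extended to $\T^3$ by trigonometric interpolation. The numbers $81$ and $108$ only normalise the coefficients in \eqref{NS}.

We use the following known result. The norms $\|\cdot\|_s$ and the cutoff $W_{\le M}$ are defined in Section 2.

\begin{theorem}[{\cite{ZZ15}, \cite[Section 3.2]{ZZ14}}]\label{known}
Let $z\in(1/2,1)$. Equation \eqref{NS} has a maximal solution $u\in C([0,\tau);\mathcal C^{-z})$, $\tau>0$, with the following properties.
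The times $\tau_L=L\wedge\inf\{t:\|u(t)\|_{-z}\ge L\}$ are smaller than $\tau$ and increase to $\tau$.
The classical solutions of \eqref{NS} with $W_{\le M}$ in place of $W$ converge to $u$ in $C([0,\tau_L];\mathcal C^{-z})$ in probability as $M\to\infty$.
The process $u(t)-\int_0^te^{(t-s)\Delta}P\,dW_s$ is locally bounded in $\mathcal C^{-1/4}$ on $(0,\tau)$.
\end{theorem}

The stochastic estimates in these references are written for noise with zero spatial mean. The mean is restored by a Galilean change of frame. Our main result is the following.

\begin{theorem}\label{main}
Let $z\in(1/2,1)$ and $L>0$. For each $\eps$ the lattice gas and $W$ can be defined on one probability space so that
$$\sup_{t\in[0,\tau_L]}\|u^\eps(t)-u(t)\|_{-z}\to0\qquad\text{in probability as }\eps\to0 .$$
\end{theorem}

\begin{remark}
i) The bias $\sqrt\eps$ is the weakly asymmetric scaling of \cite{BG97}. The branching rate is of order one, so the gas is not asymptotically Gaussian at the lattice scale.

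ii) Transition (i) produces the viscosity and (iii) produces the noise. Together with the bias, (ii) produces the convection and (iv) produces the pressure.

iii) We treat only the gas started at rest, and we claim nothing after $\tau$. We do not know whether $\tau=\infty$ almost surely. For the deterministic equation with a smooth force, see the blow-up construction in \cite{LR26} and the references there.
\end{remark}

\noindent\textbf{Structure of the paper.} Section 2 fixes the notation. In Section 3 we estimate the linear operators, state the Boltzmann-Gibbs principle (Proposition \ref{BG}), prove the stability estimate and deduce Theorem \ref{main}. Proposition \ref{BG} is proved in Section 4.

\section{Besov spaces and notation}

Put $N=\eps^{-1}$ and $c=\sqrt N$. All times lie in a fixed interval $[0,T]$. The letters $C,\kappa$ denote positive constants which may change from line to line. When they occur in an exponent they are absolute. Constants in $\lesssim$ may depend on $T$ and on the parameters $\delta,p$ below. We write $\lambda\sim\mu$ for $\lambda\lesssim\mu\lesssim\lambda$.

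On $\T_\eps$ the integral means $\eps^3\sum_x$, and frequencies are taken modulo $n$. Fourier coefficients are normalised so that $\hat F(0)$ is the spatial mean. Fix a smooth even function $\chi$ on $\R^3$ with $\chi=1$ for $|k|\le1$ and $\chi=0$ for $|k|\ge2$. The letters $\lambda,\mu,\nu,\alpha,\beta,\gamma,\Lambda,K,M$ denote dyadic integers, and powers such as $\mu^{3/2}$ are rounded to dyadic integers when they are used as frequencies.

Let $F_{\le\lambda}$ be the image of $F$ under the multiplier $\chi(k/\lambda)$, except that on $\T_\eps$ we set $F_{\le\lambda}=F$ for $\lambda>N$. Define
$$F_1=\Delta_1F=F_{\le1},\qquad F_\lambda=\Delta_\lambda F=F_{\le\lambda}-F_{\le\lambda/2}\quad(\lambda\ge2),\qquad [F]_\mu=F_{\le\mu}-\hat F(0).$$
The usual rules for the Fourier support of a product hold on $\T^3$ and on $\T_\eps$. The space $\mathcal C^s(\T^3)$ has the norm $\|F\|_s=\sup_\lambda\lambda^s\|F_\lambda\|_{L^\infty}$. We use the product estimate (see \cite{BCD11})
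\begin{equation}\label{prod}
\|FF'\|_{-1/10}\lesssim\|F\|_{-1/10}\|F'\|_{2/5}.
\end{equation}
Trigonometric interpolation increases the supremum norm by at most a factor $C(\log N)^3$.

For a Fourier multiplier $m$ with convolution kernel $\check m$ put
$$|m|_\lambda=\sup_x\lambda^{-3}(1+\lambda|x|)^6|\check m(x)|.$$
If $m$ is supported in $|k|\lesssim\lambda$ and its derivatives of order $j\le6$ are bounded by $a\lambda^{-j}$, then $|m|_\lambda\lesssim a$. This follows by integration by parts and periodisation.

Finally, if a martingale $Y$ starts at $0$ and has jumps bounded by $a$, the Burkholder-Rosenthal inequality gives, for $p\ge2$,
\begin{equation}\label{BR}
\Big\|\sup_{t\le T}|Y_t|\Big\|_{L^p(\Omega)}\lesssim\|\langle Y\rangle_T^{1/2}\|_{L^p(\Omega)}+a .
\end{equation}

\section{Proof of the main result}

\subsection{Estimates for the linear operators}

Equip $\R^\cV$ with the scalar product $(\phi,\psi)=\sum_vw_v\phi_v\psi_v$. Odd moments of $w$ vanish, and
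\begin{equation}\label{mom}
\sum w_v=216,\quad\sum w_vv_iv_j=72\delta_{ij},\quad\sum w_vv_iv_jv_kv_l=24(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{equation}
Let $\Pi$ be the orthogonal projection onto the linear functions of $v$, and $\Pi^\perp=1-\Pi$. We identify $u\in\R^3$ with the linear function $\frac32v\cdot u$. Then $\Pi\phi$ is identified with $\frac1{108}\sum w_vv\phi_v$. Let $V_i$ and $\Pi_0$ denote multiplication by $v_i$ and by $1_{v=0}$.

For $S$ indexed by unordered pairs of distinct velocities define
$$(\cQ S)_v=\frac2{w_v}\sum_{(v,v_*,v',v_*')\text{ admissible}}(S_{v'v_*'}-S_{vv_*}),$$
where $v$ is fixed in the sum. Put
$$S(\phi)_{vv_*}=\phi_v\phi_{v_*},\qquad\cL\phi=-\cQ\big((\phi_v+\phi_{v_*})_{v,v_*}\big),\qquad\cM=\zeta\cL+\zeta^{-1}\Pi_0 .$$
We call $\phi$ or $S$ even or odd according to its behaviour under reversal of all velocities, and we denote the even part by a superscript $+$. The operators $\cQ$ and $\cM$ preserve parity.

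Set $f_v=\eta_v/w_v$, $g=c(f-1)$ and $S=S(g)$. Then $u^\eps=\Pi g$. Computing the drift of $\eta$ from (i)--(iv) gives
\begin{equation}\label{kin}
d\hat g(k)=-\big(l(k)+ic\,s(k)\cdot V+c^2\cM\big)\hat g(k)\,dt+\zeta c\,\cQ\hat S(k)\,dt+d\hat m(k),\qquad g(0)=0,
\end{equation}
where $l(k)=\eps^{-2}\sum_j(2-2\cos\eps k_j)$, $s_j(k)=\eps^{-1}\sin\eps k_j$, and $m$ is a martingale.

\begin{lemma}\label{alg}
Let $\zeta\ge\zeta_0$, a large constant. The matrix $\cM$ is symmetric, $\cM\Pi=0$, $\cM\ge\kappa\zeta^{-1}\Pi^\perp$, $\Pi\cQ=0$ and $\Pi V_i\Pi=0$. Let $\cM^{-1}$ be the inverse on the range of $\Pi^\perp$, extended by zero. Define
$$B_\zeta(k)=-|k|^2-\Pi(k\cdot V)\cM^{-1}(k\cdot V)\Pi,\qquad
q_\zeta(u,u)=\frac1{108}\sum_vw_v\,v\otimes v\,\big(\zeta\cM^{-1}\cQ S(u)\big)_v .$$
Then, with a constant $a_0>0$ and quadratic forms $p_\zeta$ with bounded coefficients,
$$B_\zeta(k)=-|k|^2-a_0\zeta\,k\otimes k+O(\zeta^{-1}|k|^2),\qquad q_\zeta(u,u)=\tfrac12u\otimes u+p_\zeta(u)\,\mathrm{Id}+O(\zeta^{-2}|u|^2).$$
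\end{lemma}

\begin{proof}
The symmetries of the set of admissible quadruples give
$$(\cQ S,\phi)=-\frac12\sum(S_{v'v_*'}-S_{vv_*})(\phi_{v'}+\phi_{v_*'}-\phi_v-\phi_{v_*}).$$
So $\cL$ is symmetric and nonnegative, its kernel consists of the functions conserved by all collisions, and the range of $\cQ$ is orthogonal to this kernel. If two velocities differ in the $i$-th coordinate, exchanging this coordinate is an admissible collision. Hence a conserved function has the form $\sum_i\phi^i(v_i)$. The collision $(e_i,e_j-e_i)\to(0,e_j)$, $j\neq i$, shows that each $\phi^i$ is affine. Thus $\ker\cL$ consists of the affine functions.

Split the range of $\Pi^\perp$ into the constants and $(\ker\cL)^\perp$. With $a=w_0/216$, block inversion gives
$$\cM=\begin{pmatrix}a\zeta^{-1}&O(\zeta^{-1})\\O(\zeta^{-1})&\zeta\cL+O(\zeta^{-1})\end{pmatrix},\qquad
\cM^{-1}=\begin{pmatrix}\zeta/a+O(\zeta^{-1})&O(\zeta^{-1})\\O(\zeta^{-1})&\zeta^{-1}\cL^{-1}+O(\zeta^{-3})\end{pmatrix}.$$
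With \eqref{mom} this proves everything except the formula for $q_\zeta$. If $\phi$ is linear, then $(\phi_v+\phi_{v_*})^2$ is conserved, so $\cQ S(\phi)=\frac12\cL(\phi^2)$. Hence $\zeta\cM^{-1}\cQ S(\phi)$ equals $\frac12\phi^2$ plus a constant of size $O(|\phi|^2)$ plus $O(\zeta^{-2}|\phi|^2)$. Take $\phi=\frac32v\cdot u$ and use \eqref{mom}.
\end{proof}

Let $G_t$ be the semigroup of the linear part of \eqref{kin}. Put
$$D_t=\zeta c\,G_t\cQ,\qquad b(\lambda)=\min(\lambda^{-1},c\lambda^{-2}).$$

\begin{lemma}\label{semi}
We have
\begin{gather}
|\Delta_\lambda G_t|_\lambda\lesssim\zeta^Ce^{-\kappa\lambda^2t},\qquad
|\Delta_\lambda(G_t)_{vv'}|_\lambda\lesssim\zeta^C(1\wedge c^2t)e^{-\kappa\lambda^2t}\quad(v\ne v'),\label{G}\\
|\Delta_\lambda D_t|_\lambda\lesssim\zeta^C\big(ce^{-\kappa c^2t/\zeta}+\lambda\wedge c\big)e^{-\kappa\lambda^2t}.\label{D}
\end{gather}
Moreover $\int_0^T|D_t(0)|dt\lesssim\zeta^2/c$ and $|\Pi^\perp G_t(k)\Pi|\lesssim\zeta|k|/c$.
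\end{lemma}

\begin{proof}
For $\xi\in\mathbb C^3$ let $E_t(\xi)=\exp(-t(ic\,\xi\cdot V+c^2\cM))$, so that $G_t(k)=e^{-tl(k)}E_t(s(k))$. Since $\Pi V_i\Pi=0$,
$$-\mathrm{Re}\big((ic\,\xi\cdot V+c^2\cM)\phi,\phi\big)\le Cc|\mathrm{Im}\,\xi||\phi||\Pi^\perp\phi|-\kappa c^2\zeta^{-1}|\Pi^\perp\phi|^2\le C\zeta|\mathrm{Im}\,\xi|^2|\phi|^2 .$$
So $|E_t|\lesssim1$ in the strip $|\mathrm{Im}\,\xi|\lesssim(\zeta t)^{-1/2}$. In this strip, Duhamel's formula around $e^{-tc^2\cM}$ gives
$$|E_t\Pi^\perp|\lesssim e^{-\kappa c^2t/\zeta}+1\wedge(\zeta|\xi|/c),\qquad|\Pi^\perp E_t\Pi|\lesssim\zeta|\xi|/c .$$
If $c^2t\le1$, Duhamel's formula around the diagonal matrix $e^{-itc\,\xi\cdot V}$ shows that the off-diagonal entries of $E_t$ are $O(\zeta c^2t)$ there.

Apply Cauchy's estimates on polydiscs of radius $\lambda\wedge(\zeta t)^{-1/2}$. Each derivative costs a factor $\lambda^{-1}(1+\zeta\lambda^2t)^{1/2}$. The powers of $\lambda^2t$ are absorbed by $e^{-tl(k)}$, since $l(k)\ge\kappa|k|^2$. This gives \eqref{G} and, as $\cQ=\Pi^\perp\cQ$, also \eqref{D}. Finally $D_t(0)=\zeta ce^{-tc^2\cM}\cQ$.
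\end{proof}

For $\zeta\in[\zeta_0,\infty)$ let $\Gamma^\zeta_t$ be the multiplier $e^{tB_\zeta(k)}$ on $\T^3$. Set $\Gamma^\infty_t=e^{t\Delta}P$ and $q_\infty(u,u)=\frac12u\otimes u$. We regard $q_\zeta$ as a symmetric bilinear map, and we often omit $\zeta$. Define
$$I[F](t)=-\int_0^t\Gamma_{t-s}\dv F(s)\,ds,\qquad X(t)=\int_0^t\Gamma_{t-s}\,dW_s .$$

\begin{lemma}\label{gam}
The matrix $\Gamma_t^\zeta(k)$ is symmetric and even in $k$. For $t>0$ it converges to $\Gamma_t^\infty(k)$ as $\zeta\to\infty$. Uniformly in $\zeta\in[\zeta_0,\infty]$,
$$|\Delta_\lambda\Gamma_t|_\lambda+\lambda^{-1}|\Delta_\lambda\Gamma_t\dv|_\lambda\lesssim e^{-\kappa\lambda^2t}.$$
\end{lemma}

\begin{proof}
The block $\lambda=1$ has finitely many modes, and $|\Gamma_t(k)|\le1$. For the other blocks, $\Gamma_t(\lambda k)=\Gamma_{\lambda^2t}(k)$, so it suffices to bound $\Gamma_t$ in the algebra $C^6(\{1/2\le|k|\le2\})$. Without the last term in the expansion of $B_\zeta$, the exponential is
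$$e^{-t|k|^2}P(k)+e^{-t(1+a_0\zeta)|k|^2}(1-P(k)).$$
Its norm is at most $Ce^{-\kappa t}$, uniformly in $\zeta$. The last term is a quadratic polynomial with coefficients $O(\zeta^{-1})$. Duhamel's formula and Gronwall's lemma give the bound $Ce^{-(\kappa-C/\zeta)t}$ and the convergence.
\end{proof}

From now on $\delta>0$ is a small parameter, which is fixed in the proof of Theorem \ref{main}.

\begin{lemma}\label{gauss}
There is a random variable $Z$, with moments bounded uniformly in $\zeta$, such that for all $s,t\le T$, $y\in\T^3$ and $\nu'\sim\nu$,
$$\|X_\nu(t)\|_{L^\infty}\le Z\nu^{1/2+\delta/2},\qquad\|X_\nu(t)\otimes X_{\nu'}(s,\cdot-y)-\mathcal E(y)\|_{-1/10}\le Z\nu^{9/10+\delta}.$$
Here $\mathcal E(y)$ is the expectation of the product. It is constant in space and even in $y$. Moreover $X^\zeta\to X^\infty$ in $C([0,T];\mathcal C^{-z})$ in probability for $z>1/2$.
\end{lemma}

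\begin{proof}
Since $B_\zeta(k)$ is symmetric and at most $-|k|^2$, we have $E|\hat X(t,k)|^2\lesssim(1+|k|)^{-2}$ and $E|\hat X(t,k)-\hat X(s,k)|^2\lesssim|t-s|$. So $X_\nu(t,x)$ has variance $O(\nu)$. By Wick's formula, the block $\Delta_\mu$ of the centred product has variance $O(\mu^3\nu^{-1})$, and it vanishes unless $\mu\lesssim\nu$. Increments in $(s,t,x,y)$ over a distance $\varrho$ have variance $O(\nu^C\varrho)$.

Interpolate between these bounds. Gaussian hypercontractivity and Kolmogorov's criterion then give the suprema, with an arbitrarily small loss in the power of $\nu$. The function $\mathcal E$ is even because $\Gamma$ is even in $k$. The last claim follows from the first bound, with $\delta<2z-1$, and the convergence of each mode.
\end{proof}

\subsection{Construction of solutions to the approximating equations}

For $\zeta\in[\zeta_0,\infty]$ let $\bar u^M=\bar u^{M,\zeta}$ be the maximal spatially smooth solution of
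\begin{equation}\label{ref}
\bar u^M=X_{\le M}+y^M,\qquad y^M=I[q(\bar u^M,\bar u^M)].
\end{equation}
For $\zeta=\infty$ these are the approximations in Theorem \ref{known}. We treat two cases together.

\begin{itemize}
\item[(L)] $g$ is the lattice field in \eqref{kin}.
\item[(G)] $g=\bar u^M$. In this case we put $N=M$, $S(g)=q(g,g)$, $G_t=\Gamma_t$, $D_t=-\Gamma_t\dv$, $c=\infty$ and $b(\lambda)=\lambda^{-1}$. We regard $g$ as odd and $S$ as even. All estimates are uniform in $\zeta$.
\end{itemize}

Let $a(\nu)=\nu^{1/2}(1\wedge N/\nu)^{10}$ and
$$T_*=T\wedge\inf\{t:\|g_\nu(t)\|_{L^\infty}\ge N^\delta a(\nu)\text{ for some }\nu\}.$$
In case (L) one transition changes $g_\nu$ by $O(c\eps^3\nu^3)=O(\nu^{1/2})$. So in both cases $\|g_\nu\|_{L^\infty}\lesssim N^\delta a(\nu)$ on $[0,T_*]$. In case (L) this implies $f\lesssim N^\delta$.

For a random field $F$ we write $F\prec B$, or $F=O_\prec(B)$, if for every $p<\infty$ and all large $N$
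$$\sup_{t,x}\|1_{t\le T_*}F(t,x)\|_{L^p(\Omega)}\lesssim N^{C\delta}B,$$
with $C$ independent of $p$ and $\delta$. For example $g_\nu\prec\nu^{1/2}$.

Such bounds become uniform after an integration in time. Suppose that $F\prec B$, and convolve $F$ with a causal space-time kernel which is bounded by $N^C$ and has $L^1$ norm at most $a\ge N^{-C}$. By H\"older's inequality with large $p$ and Markov's inequality, the result is at most $N^{C\delta}aB$ for all $x$ and all $t\le T_*$, with probability at least $1-N^{-1}$. In case (L), bounds obtained from \eqref{BR} for stochastic convolutions are also uniform in $t\le T_*$ and $x$, with probability tending to one and an arbitrarily small loss in the power of $N$. For this take a union bound over a time grid of mesh $N^{-50}$. With probability tending to one, at most one transition occurs between neighbouring grid points.

The following Boltzmann-Gibbs principle is proved in Section 4.

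\begin{proposition}\label{BG}
If $\delta$ is small enough, then in both cases, for $\mu\le\lambda$,
\begin{equation}\label{BG1}
[S]_\mu\prec\mu,\qquad[S-S(g_{\le\lambda})]^+_\mu\prec\mu^{3/2}\lambda^{-1/2}+\lambda^{-1/100}+\mu^5/c .
\end{equation}
In case (L) there is a deterministic even vector $e(t)$ with $|e(t)|\le N^{o(1)}$ such that
\begin{equation}\label{BG2}
\Pi^\perp\hat g(k)\prec|k|^2/c\quad(k\ne0),\qquad\Pi^\perp\hat g(0)-e(t)\prec c^{-1/2}.
\end{equation}
With probability tending to one, \eqref{BG2} holds uniformly in $t\le T_*$ up to a factor $N^{C\delta}$.
\end{proposition}

Let $\delta_0>0$ be a small absolute constant. We call $U$ a \emph{$K$-approximate solution} on $[0,T']$ if, on this interval and for all $\mu\le\lambda\le K$,
\begin{equation}\label{app}
\begin{gathered}
\|U_\mu\|_{L^\infty}\le K^{\delta_0}\mu^{1/2},\\
\big\|\Delta_\mu\big(U-X-I[q(U_{\le\lambda},U_{\le\lambda})]\big)\big\|_{L^\infty}\le K^{\delta_0}\big(\mu^{1/2}\lambda^{-1/2}+\mu^{-1}\lambda^{-1/100}\big).
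\end{gathered}
\end{equation}
The next lemma is deterministic. Its last step uses the paracontrolled ansatz of \cite{GIP15}, with the resonant term treated as an operator as in \cite{GKO24}.

\begin{lemma}\label{stab}
Let $U,U'$ be $K$-approximate solutions on $[0,T']$, $T'\le T$. Suppose that $\|\Delta_\mu(U'-X)\|_{L^\infty}\le R\mu^{1/4}$ for $\mu\le K$. If $K\ge K_0(Z,R,T)$, then on $[0,T']$
$$\|\Delta_\mu(U-U')\|_{L^\infty}\le K^{-\kappa}\mu^{1/4}\qquad\text{for all }\mu\le K .$$
\end{lemma}

\begin{proof}
Put $h=U-U'$ and $Y=U'-X$, and write $|\cdot|$ for the supremum norm in space. By Lemma \ref{gam}, $\Delta_\mu I$ gains a factor $\mu^{-1}$ in $L^\infty$.

\emph{Step 1: regularity of $h$.} Taking $\lambda=\mu$ in \eqref{app} gives $|h_\mu|\lesssim K^{\delta_0}$ for $\mu\le K$. For $\mu\le K^{2/3}$ take $\lambda=\mu^{3/2}$. Then
$$|h_\mu|\lesssim K^{C\delta_0}(\mu^{-1}\lambda^{1/2}+\mu^{1/2}\lambda^{-1/2})\lesssim K^{C\delta_0}\mu^{-1/4}.$$
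For $\mu\le K^{1/3}$ take $\lambda=\mu^2$. In $\Delta_\mu q(h_\alpha,(U+U')_\beta)$ either $\alpha,\beta\lesssim\mu$ or $\alpha\sim\beta$. So
\begin{equation}\label{half}
|h_\mu|\lesssim K^{C\delta_0}\big(\mu^{-1}(\mu^{1/2}+\lambda^{1/4})+\mu^{1/2}\lambda^{-1/2}\big)\lesssim K^{C\delta_0}\mu^{-1/2}.
\end{equation}

\emph{Step 2: a closed equation.} Let $K_1=K^{1/12}$ and $\rho=K^{-1/2000}$. For $\mu\le K_1$ use \eqref{app} with $\lambda=\lambda(\mu)=K_1\vee\mu^4\le K^{1/3}$. Its right side is at most $2K^{\delta_0}K_1^{-1/100}\mu^{-3/4}$.

The difference of the quadratic terms is $q(h_{\le\lambda},(2X+2Y+h)_{\le\lambda})$. It contains a block $h_\alpha$ with $\alpha>K_1$ only if $\mu>K_1^{1/4}$. The other factor then has frequency $O(\alpha)$. By \eqref{half} these terms contribute $O(K^{C\delta_0}\mu^{-1})=O(K^{C\delta_0}K_1^{-1/16}\mu^{-3/4})$. Hence, for small $\delta_0$ and large $K$,
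\begin{equation}\label{closed}
h_\mu=\Delta_\mu I\big[q\big(h_{\le K_1},2(X+Y)_{\le\lambda(\mu)}+h_{\le K_1}\big)\big]+O(\rho\mu^{-3/4}),\qquad\mu\le K_1 .
\end{equation}

\emph{Step 3: the linear estimate.} Constants now depend on $Z$ and $R$, but not on $K$. For $\mu\le K_1$ define
$$h^\flat_\mu=2\sum_\gamma\Delta_\mu I[q(h_{\le\gamma/16},X_\gamma)],\qquad h^\sharp_\mu=h_\mu-h^\flat_\mu .$$
Only $\mu/4\le\gamma\le4\mu\le\lambda(\mu)$ contribute to $h^\flat_\mu$. Let
$$H(t)=\sup_{s\le t}\max_{\mu\le K_1}\big(\mu^{2/5}|h_\mu^\flat(s)|+\mu^{3/5}|h^\sharp_\mu(s)|\big).$$
By \eqref{closed}, $h^\sharp_\mu=\Delta_\mu I[F^\mu]+O(\rho\mu^{-3/4})$, where $F^\mu$ collects the remaining products. We claim that
\begin{equation}\label{Fmu}
|\Delta_\mu F^\mu(t)|\lesssim\mu^{1/4}(H(t)+H(t)^2).
\end{equation}
For $q(h,Y)$ and $q(h,h)$ this follows from $|h_\alpha|\le H\alpha^{-2/5}$ and $|Y_\beta|\le R\beta^{1/4}$. For $q(h_\alpha,X_\beta)$ with $\beta\le\alpha/16$ it follows from $\alpha\sim\mu$. The terms $q(h^\sharp_\alpha,X_\beta)$ with $\alpha\sim\beta$ are summable, because $3/5>1/2+\delta/2$.

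It remains to treat $q(h^\flat_\alpha,X_\beta)$ with $\alpha\sim\beta$. Its components are finite sums of terms
$$\int_0^t\!\!\int k_\alpha(t-s,y)\,X_\beta(t,x)X_\gamma(s,x-y)\,h_{\le\gamma/16}(s,x-y)\,dy\,ds,\qquad\gamma\sim\alpha,$$
where $k_\alpha$ is an entry of the kernel of $\Delta_\alpha\Gamma\dv$. Replacing $h_{\le\gamma/16}(s,x-y)$ by $h_{\le\gamma/16}(s,x)$ costs $O(\alpha^{-2/5+\delta}H(t))$. Since $k_\alpha$ is odd in $y$ and $\mathcal E$ is even, we may then subtract $\mathcal E(y)$ from the product of the two Gaussian factors. By Lemma \ref{gauss} and \eqref{prod}, the result has $\mathcal C^{-1/10}$ norm $O(\alpha^{-1}\alpha^{9/10+\delta}H(t))$. Both bounds are summable in $\alpha$, which proves \eqref{Fmu}.

Using $\mu^{2\theta}e^{-\kappa\mu^2r}\lesssim r^{-\theta}$ in the formulas for $h^\flat_\mu$ and $h^\sharp_\mu$, we obtain
$$H(t)\le C\rho+C\int_0^t(t-s)^{-24/25}\big(H(s)+H(s)^2\big)ds .$$
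The right side is continuous in $t$. A continuity argument and the singular Gronwall lemma give $H(T')\lesssim\rho$. This proves the lemma for $\mu\le K_1$. For $\mu>K_1$ use $|h_\mu|\lesssim K^{\delta_0}$.
\end{proof}

\begin{proposition}\label{chain}
Let $R\ge1$ and $\vartheta>0$. There is $M_0$ such that the following holds for all $M\ge M_0$ and $\zeta\in[\zeta_0,\infty]$. Let $\sigma=T\wedge\inf\{t:\|y^M(t)\|_{-1/4}\ge R\}$, where the norm is infinite after explosion. With probability at least $1-\vartheta$, for every $M'\ge M$ the function $\bar u^{M'}$ is spatially smooth on $[0,\sigma]$, is an $M'/4$-approximate solution there, and
$$\sup_{t\le\sigma}\|y^{M'}(t)-y^M(t)\|_{-1/4}\le M^{-\kappa}.$$
\end{proposition}

\begin{proof}
Let $T_*^M$ be the time $T_*$ for $\bar u^M$. Take $\delta$ small compared with $\delta_0$. By \eqref{BG1}, the following holds on $[0,T_*^M]$ with probability $1-O(M^{-1/2})$: the function $\bar u^M$ is a $K$-approximate solution for $K=M/4$ and $K=M/8$, and $\|y^M_\mu\|_{L^\infty}\le M^{C\delta}$ for all $\mu$. We work on the event that this holds for every $M'\ge M$ and that $Z$ is bounded by a constant depending on $\vartheta$.

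We first show that
\begin{equation}\label{noexit}
\|y^M(T^M_*)\|_{-1/4}\le R+1\quad\text{implies}\quad T_*^M=T .
\end{equation}
For $\nu\le4M$ we have $\|\bar u^M_\nu(T_*^M)\|_{L^\infty}\lesssim(Z+R)\nu^{1/2+\delta/2}$. For $\nu>4M$, one of the two factors in $\Delta_\nu q(\bar u^M,\bar u^M)$ has frequency at least $\nu/8$, and $\|\bar u^M\|_{L^\infty}\lesssim M^{1/2+\delta}$. So $\|\bar u^M_\nu\|_{L^\infty}\lesssim\nu^{-1}M^{1/2+2\delta}a(\nu)$. For large $M$ both bounds are below $\frac12M^\delta a(\nu)$, which proves \eqref{noexit}. In particular $T_*^M\ge\sigma$.

Suppose inductively that $T_*^{M'}\ge\sigma$ and $\|y^{M'}\|_{-1/4}\le R+1$ on $[0,\sigma]$. Apply Lemma \ref{stab} with $K=M'/4$, and use the bound $(M')^{C\delta}$ at frequencies above $K$. This gives $\|y^{2M'}-y^{M'}\|_{-1/4}\le(M')^{-\kappa}$ on $[0,\sigma\wedge T_*^{2M'}]$. The sum of these errors over dyadic $M'\ge M$ is $O(M^{-\kappa})$. So \eqref{noexit} gives $T_*^{2M'}\ge\sigma$, and the induction continues.
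\end{proof}

\subsection{Estimate for $u^\eps-\bar u^M$ and the proof of Theorem \ref{main}}

In this subsection $g$ and $T_*$ refer to case (L), $\zeta=\zeta_\eps$, and $K=N^{1/10000}$. We first construct $W$ by a coupling of Yurinskii's type \cite{Yur77}.

\begin{lemma}\label{coupl}
The lattice gas can be coupled with $W$ so that, with probability tending to one,
$$\sup_{t\le T_*}\max_{|k|\le2K}|\Pi\hat m(t,k)-\hat W(t,k)|\lesssim K^{-20}.$$
\end{lemma}

\begin{proof}
Let $(\varphi_j)_{j\le d}$, $d\lesssim K^3$, be the real orthonormal trigonometric basis of vector fields with frequencies $|k|\le2K$. Let $Y_j=\int\Pi m\cdot\varphi_j$. Transitions (ii) and (iv) conserve momentum at each site. Transition (i) contributes $O(N^\delta\eps^2K^2)$ to $\frac d{dt}\langle Y_i,Y_j\rangle$. By \eqref{mom}, transition (iii) contributes
$$\frac{2\cdot81}{108^2}\sum_vw_v\int(1+g_v/c)(v\cdot\varphi_i)(v\cdot\varphi_j)=\delta_{ij}+O(N^\delta K^{1/2}/c).$$
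After $T_*$ continue $Y$ by an independent Brownian motion. Then $\frac d{dt}\langle Y_i,Y_j\rangle=\delta_{ij}+O(N^{-1/4})$ on $[0,T]$, and the jumps of $Y_j$ are $O(c\eps^3)$.

Let $Y'$ be a standard Brownian motion in $\R^d$. Let $\mathbf Y,\mathbf Y'$ be the vectors of values of $Y,Y'$ on a uniform time grid with $J=K^{60}$ points. Let $F$ have partial derivatives of order at most three bounded by $a$. On each grid interval, apply It\^o's formula along $Y$ to the solution of the backward heat equation which computes the conditional expectation of $F(\mathbf Y')$. This gives
$$|EF(\mathbf Y)-EF(\mathbf Y')|\lesssim a(dJ)^3N^{-1/4}.$$
For a closed set $\mathcal A$, let $\mathcal A^\varrho$ be its $\varrho$-neighbourhood in the maximum norm, with $\varrho=K^{-20}$. Take for $F$ the indicator of $\mathcal A^\varrho$ convolved with a product mollifier at scale $\varrho$. Then $a\lesssim\varrho^{-3}$, and
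$$\mathbb P(\mathbf Y\in\mathcal A)\le\mathbb P(\mathbf Y'\in\mathcal A^{2\varrho})+CK^{249}N^{-1/4}.$$
By Strassen's theorem \cite{Str65} there is a coupling with $\mathbb P(|\mathbf Y-\mathbf Y'|>2\varrho)\le CK^{249}N^{-1/4}$.

By \eqref{BR}, with probability tending to one all coordinates of both processes oscillate by at most $J^{-1/3}$ on every grid interval. Finally sample the lattice gas and $W$ from their conditional laws given $\mathbf Y$ and $\mathbf Y'$.
\end{proof}

This coupling need not be adapted. That causes no harm, since Lemma \ref{stab} is deterministic.

\begin{lemma}\label{latapp}
Let $\delta$ be small. With probability tending to one, $u^\eps$ is a $K$-approximate solution on $[0,T_*]$, and on this interval
\begin{equation}\label{hilo}
\|g_\nu\|_{L^\infty}\lesssim\|u^\eps_\nu\|_{L^\infty}+N^{o(1)}\quad(\nu\le K),\qquad\|g_\nu\|_{L^\infty}\lesssim N^{2\delta/3}\nu^{1/2}\quad(\nu>K).
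\end{equation}
\end{lemma}

\begin{proof}
For $|k|\le2K$ introduce the Chapman-Enskog variable
$$\hat U=\Pi\hat g-ic^{-1}\Pi(s\cdot V)\cM^{-1}\hat g .$$
The terms of order $c$ in \eqref{kin} cancel, and
\begin{align*}
d\hat U={}&\big(-l\hat U-\Pi(s\cdot V)\cM^{-1}(s\cdot V)\hat g-i\Pi(s\cdot V)\zeta\cM^{-1}\cQ\hat S\big)dt\\
&+\Pi\,d\hat m-ic^{-1}\Pi(s\cdot V)\cM^{-1}d\hat m .
\end{align*}
For $k=0$ this reads $d\hat U=\Pi\,d\hat m$. For $k\ne0$ we replace $\hat g$ by $\hat U$ in the second term, using \eqref{BG2}, and we replace $l(k),s(k)$ by $|k|^2,k$. These errors, the last martingale and $\hat U-\hat u^\eps$ are all $O_\prec(K^{10}/c)$.

By parity the third term depends only on $\hat S^+$. For $\lambda\le K$, \eqref{BG2} gives $g_{\le\lambda}=u^\eps_{\le\lambda}+e(t)+O_\prec(K^5c^{-1/2})$. The products of $e(t)$ with $u^\eps_{\le\lambda}$ are odd, and $S(e(t))$ is constant in space. So
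$$[S(g_{\le\lambda})]_\mu^+=[S(u^\eps_{\le\lambda})]_\mu+O_\prec(K^6c^{-1/2}).$$
With $S(u^\eps_{\le\lambda})$ in place of $S$, the third term is the Fourier coefficient of $-\dv q(u^\eps_{\le\lambda},u^\eps_{\le\lambda})$.

Now write the equation for $\hat U$ in mild form with the semigroup $\Gamma$. By Lemma \ref{coupl} and an integration by parts in time, replacing $\Pi m$ by $W$ costs $O(\zeta K^{-18})$ in each mode. The remaining part of $S^+$ is estimated by \eqref{BG1} and Lemma \ref{gam}. This gives \eqref{app} once $N^{C\delta}\le K^{\delta_0}$.

The first bound in \eqref{hilo} follows from \eqref{BG2}. For the second, write
$$g_\nu(t)=\int_0^t\Delta_\nu G_{t-s}\,dm_s+\int_0^t\Delta_\nu D_{t-s}S(s)\,ds .$$
Before $T_*$ the transition rates at each site are $O(N^{2+\delta})$. So the first integral has bracket $O(\zeta^CN^\delta\nu)$ and jumps $O(\zeta^C\nu^{1/2})$. By \eqref{D} and \eqref{BG1}, the second integral is $O_\prec(b(\nu)\nu)=O_\prec(1)$. Since $\nu>K$, the bound follows for small $\delta$.
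\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $T=L+1$ and $\vartheta>0$. Choose $\delta$ so small that the results above hold and $N^{2\delta}K^{1/2-z}\to0$. Put $y=u-X^\infty$.

\emph{Step 1: the limit equation.} Apply Proposition \ref{chain} with $\zeta=\infty$ and $R=1$, and let $M'\to\infty$ using Theorem \ref{known}. With probability as close to one as we like, $y$ is bounded in $\mathcal C^{-1/4}$ near $t=0$. By the last claim of Theorem \ref{known}, $\sup_{t\le\tau_L}\|y\|_{-1/4}$ is therefore almost surely finite. Choose $R$ so that it is at most $R-2$ with probability at least $1-\vartheta$.

Apply the proposition again with this $R$ and a large fixed $M$. With probability at least $1-2\vartheta$,
\begin{equation}\label{s1}
\|y^{M,\infty}-y\|_{-1/4}\le M^{-\kappa}
\end{equation}
on $[0,\sigma\wedge\tau_L]$. Then $\|y^{M,\infty}\|_{-1/4}\le R-1$ there, so $\sigma>\tau_L$.

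\emph{Step 2: the limit $\zeta\to\infty$ for fixed $M$.} By Lemmas \ref{alg} and \ref{gam} and dominated convergence, $I^\zeta[q_\zeta(\bar u^{M,\infty},\bar u^{M,\infty})]\to y^{M,\infty}$ uniformly on $[0,\tau_L]\times\T^3$. Here we use that $P$ annihilates $\dv(p_\zeta\,\mathrm{Id})$. Also $X^\zeta_{\le M}\to X^\infty_{\le M}$ uniformly in probability. The operator $\Gamma_t^\zeta\dv$ has norm $O(t^{-1/2})$ on $L^\infty$, uniformly in $\zeta$. By the singular Gronwall lemma, on the event of Step 1,
\begin{equation}\label{s2}
\sup_{t\le\tau_L}\|y^{M,\zeta}-y^{M,\infty}\|_{L^\infty}\to0\quad\text{in probability}.
\end{equation}
Now apply Proposition \ref{chain} with $\zeta=\zeta_\eps$. For small $\eps$, with probability at least $1-4\vartheta$, $\bar u^{4K,\zeta}$ is a $K$-approximate solution on $[0,\tau_L]$ and
\begin{equation}\label{s3}
\sup_{t\le\tau_L}\|y^{4K,\zeta}-y^{M,\zeta}\|_{-1/4}\le M^{-\kappa}.
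\end{equation}

\emph{Step 3: the lattice gas.} Use the coupling of Lemma \ref{coupl}. By Lemmas \ref{stab} and \ref{latapp}, with probability at least $1-5\vartheta$ we have on $[0,T_*\wedge\tau_L]$
\begin{equation}\label{s4}
\|\Delta_\nu(u^\eps-X^\zeta-y^{4K,\zeta})\|_{L^\infty}\le K^{-\kappa}\nu^{1/4},\qquad\nu\le K .
\end{equation}
In particular $\|u^\eps_\nu\|_{L^\infty}\lesssim(Z+R)\nu^{1/2+\delta/2}$ for $\nu\le K$. Together with \eqref{hilo}, this shows that no block of $g$ reaches its threshold at time $T_*\wedge\tau_L$. Hence $T_*>\tau_L$.

The frequencies above $K$ of $u^\eps$, $X^\zeta$ and $y^{4K,\zeta}$ have $\mathcal C^{-z}$ norm $O(N^{2\delta}K^{1/2-z})$. Combine \eqref{s1}--\eqref{s4} with the convergence of $X^\zeta$. For small $\eps$ we obtain $\sup_{t\le\tau_L}\|u^\eps-u\|_{-z}\le3M^{-\kappa}$ with probability at least $1-6\vartheta$. Since $\vartheta$ is arbitrary and $M$ is arbitrarily large, the theorem follows.
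\end{proof}

\section{Convergence of the nonlinear terms}

In this section we prove Proposition \ref{BG}. In products, $g_\nu$ now stands for any component of any translate of $\Delta_\nu g$, and likewise $S_\nu$. All bounds are uniform in these choices. We write $S^\circ_\nu=S_\nu$ for $\nu\ge2$ and $S_1^\circ=[S]_1$.

In case (G) the blocks of $g$ above $N^2$ change $S$ by $O(N^{-8})$, and we discard them. So in both cases dyadic sums have $O(\log N)$ terms. In case (L) all frequencies satisfy $\lambda\lesssim N=c^2$.

The symbol $\langle F\rangle_a$ denotes an integral of fields of the type $F$, taken at times $t-r\le t$, against a deterministic signed measure of total variation at most $N^{o(1)}a$. By Minkowski's inequality, $[F]_\mu\prec B$ implies $[\langle F\rangle_a]_\mu\prec aB$.

\subsection{A formula for products of blocks}

\begin{lemma}\label{dyn}
Let $2\le j_0\le4$ and $\Lambda=\max_{j\le j_0}\nu_j$. Then $g_{\nu_1}\cdots g_{\nu_{j_0}}=I^1+\dots+I^6$, where
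\begin{equation}\label{mart}
[I^1]_\mu\prec\mu^{3/2}\Lambda^{(j_0-3)/2},\qquad\widehat{I^1}(0)\prec\Lambda^{(j_0-3)/2},
\end{equation}
and, with $J$ ranging over the sets of at least two indices,
\begin{align*}
I^2&=\sum_j\Big\langle S^\circ_{\nu_j}\prod_{i\ne j}g_{\nu_i}\Big\rangle_{b(\Lambda)},&
I^3&=\sum_{j:\nu_j=1}\Big\langle\hat S(0)\prod_{i\ne j}g_{\nu_i}\Big\rangle_{1/c},\\
I^4&=\sum_J\Big\langle\prod_{i\notin J}g_{\nu_i}\Big\rangle_{a_J},&
I^5&=\sum_J\sum_{\gamma\lesssim\Lambda}\Big\langle g_\gamma\prod_{i\notin J}g_{\nu_i}\Big\rangle_{a_J/c},\\
I^6&=\sum_J\sum_{v\ne v_*}\Big\langle f_vf_{v_*}\prod_{i\notin J}g_{\nu_i}\Big\rangle_{N^{-1}\prod_{j\in J}\nu_j^{1/2}}.
\end{align*}
In $I^6$ the factors $f_v,f_{v_*}$ are taken at the same site. If $j_1$ is an index of highest frequency in $J$, then
\begin{equation}\label{mass}
a_J=\Lambda^{-2}(c\eps^3)^{|J|-2}\prod_{j\in J\setminus\{j_1\}}\nu_j^3\lesssim\prod_{j\in J}\nu_j^{1/2}.
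\end{equation}
In case (L), if $J$ consists of two blocks taken in different velocities, then $a_J$ may be replaced by $c$. In case (G), $I^3=I^5=I^6=0$ and only $|J|=2$ occurs.
\end{lemma}

\begin{proof}
Consider case (L). Fix $t$, write $r=t-s$, and let $\Phi_j(s)$ be the given component and translate of $\Delta_{\nu_j}G_{r}g(s)$. Then $\Phi_j(0)=0$ and $\Phi_j(t)=g_{\nu_j}(t)$. By \eqref{G}, $\Phi_j(s)$ is an integral of blocks $g_{\nu_j}(s)$ with total mass $O(\zeta^Ce^{-\kappa\nu_j^2r})$. The drift of $\Phi_j$ is a component of $\Delta_{\nu_j}D_rS(s)$.

Index the finitely many kinds of transition by $\omega$, and let $N^2\rho_\omega(y)$ be the rate at the site $y$. Such a transition changes $\Phi_j(s,x)$ by $c\eps^3k_j^\omega(x-y)$. Here $k_j^\omega$ is a bounded linear combination of translates of entries of the kernel of $\Delta_{\nu_j}G_r$. Since $N^2c^2\eps^3=1$, the drift of $\prod_j\Phi_j$ is
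\begin{equation}\label{drift}
\sum_j(\Delta_{\nu_j}D_rS)\prod_{i\ne j}\Phi_i+\sum_J\sum_\omega(c\eps^3)^{|J|-2}\Big(\big(\textstyle\prod_{j\in J}k_j^\omega\big)*\rho_\omega\Big)\prod_{i\notin J}\Phi_i .
\end{equation}
We integrate this over $s\in[0,t]$. Every term carries a factor $e^{-\kappa\Lambda^2r}$.

The first sum gives $I^2$ and $I^3$, by Lemma \ref{semi} and
$$\int_0^\infty\big(ce^{-\kappa c^2r/\zeta}+\Lambda\wedge c\big)e^{-\kappa\Lambda^2r}dr\lesssim\zeta b(\Lambda).$$
In the second sum we estimate $k_{j_1}^\omega$ in $L^1$ and the other kernels in $L^\infty$. This gives the mass $a_J$. The inequality in \eqref{mass} uses $c\eps^3\nu^3\lesssim\nu^{1/2}$. For transitions (i), (iii) and (iv), $\rho_\omega$ is an affine function of $g/c$ with bounded coefficients, and the product of kernels has frequencies $O(\Lambda)$. This gives $I^4$ and $I^5$. For collisions $\rho_\omega=\eps\zeta f_vf_{v_*}$, which gives $I^6$.

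Transitions (i), (iii) and (iv) affect only one velocity. If $J$ consists of two blocks in different velocities, one of the two kernels is therefore an off-diagonal entry of $G_r$. By \eqref{G} the mass is then $O(\zeta^C\Lambda(1\wedge c^2\Lambda^{-2}))=O(\zeta^Cc)$.

Let $I^1$ be the martingale part. Before and after a transition at a time $s\le T_*$, we have $|\Phi_j|\lesssim N^{C\delta}\nu_j^{1/2}e^{-\kappa\nu_j^2r}$. The kernel of $[\cdot]_\mu$ has $L^2$ norm $O(\mu^{3/2})$. So, by telescoping the product and using Young's inequality, a transition at $y$ changes $[\prod_j\Phi_j]_\mu(x)$ by at most $c\eps^3\psi_r(y)$, where $\psi_r$ is deterministic and
$$\|\psi_r\|_{L^2}\lesssim N^{C\delta}\mu^{3/2}\Lambda^{(j_0-1)/2}e^{-\kappa\Lambda^2r}.$$
The martingale stopped at $T_*$ has bracket at most $N^{C\delta}\int\|\psi_r\|_{L^2}^2dr$. Its jumps are at most $c\eps^3\|\psi_r\|_{L^\infty}\le\eps\|\psi_r\|_{L^2}$. Since $\eps\lesssim\Lambda^{-1}$, \eqref{BR} gives \eqref{mart}. The mean is treated in the same way.

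In case (G) use It\^o's formula and Lemma \ref{gam}. The covariations are deterministic and constant in space, and $D_r(0)=0$.
\end{proof}

We will also use the crude bound $I^6\prec N^{-1}\prod_j\nu_j^{1/2}$.

\subsection{First bounds for the quadratic and cubic terms}

Fix a large dyadic constant $A$. Let $\lambda_*=N^{C_1\delta}$, with $C_1$ chosen below. Put
$$R_\lambda=S(g_{\le\lambda})-S(g_{\le\lambda/2}).$$
For $\lambda\ge A^2\mu$, only products $g_\lambda g_{\lambda'}$ with $\lambda'\sim\lambda$ contribute to $[R_\lambda]_\mu$. In case (L) their two velocities are different. The term $I^4$ is constant in space, so Lemma \ref{dyn} gives
\begin{equation}\label{quad}
[R_\lambda]_\mu=\sum_{\lambda_1,\lambda_2\sim\lambda}\big\langle[g_{\lambda_1}S_{\lambda_2}]_\mu\big\rangle_{b(\lambda)}+\big\langle[g]_\mu\big\rangle_1+[I^6]_\mu+O_\prec(\mu^{3/2}\lambda^{-1/2}),
\end{equation}
with $I^6\prec1$.

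\begin{lemma}\label{first}
We have $[S]_\mu\prec\mu$. For $\lambda\ge\lambda_*\vee A\mu$,
\begin{equation}\label{cub1}
b(\lambda)[g_\lambda S_{\lambda'}]_\mu=\ell+O_\prec(\mu^{3/2}\lambda^{-1}+1),
\end{equation}
where $\ell$ is a linear term of the form
\begin{equation}\label{lin}
\ell(t,x)=\int\varpi_t(dr,dy)\,\big(G_r[g]_\mu(t-r)\big)(x-y),\qquad\int(1+\lambda\sqrt r+\lambda|y-y_0|)\,|\varpi_t|\le N^{o(1)}.
\end{equation}
Here $\varpi_t$ is deterministic and $y_0$ is the translation of the block $S_{\lambda'}$. In case (L), $\hat S(0)=\mathsf s(t)+O_\prec(c^{1/2})$, where $\mathsf s$ is deterministic and $|\mathsf s|\le N^{o(1)}c$.
\end{lemma}

\begin{proof}
Fix $p$ and write $\|F\|=\sup_{t,x}\|1_{t\le T_*}F(t,x)\|_{L^p(\Omega)}$. In this proof $\prec$ refers to this $p$. Define
$$s_2(\mu)=\max_{\mu'\le\mu}\|[S]_{\mu'}\|,\qquad s_3(\mu)=\sup b(\lambda)\|[g_\lambda S_{\lambda'}]_\mu\|,$$
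where the supremum is over $\lambda\ge\lambda_*\vee A\mu$, over $\lambda'$ and over the choices of blocks. Only $\lambda'\sim\lambda$ contribute. The quantity
$$\Theta=\sup_{\lambda\ge\lambda_*}\big(\lambda^{-1}s_2(\lambda)+\lambda^{-1/2}s_3(\lambda)\big)$$
is finite by the definition of $T_*$. We show that $\Theta\prec1$.

\emph{The quadratic term.} We have $S(g_{\le\lambda})\prec\lambda$. Use this at $\lambda=A^2(\mu\vee\lambda_*)$ and use \eqref{quad} at higher frequencies. We get
\begin{equation}\label{r2}
s_2(\mu)\prec\mu+\lambda_*+\max_{\mu'\le\mu}s_3(\mu').
\end{equation}

\emph{The mean in case (L).} We have $S(g_{\le c^{1/2}})\prec c^{1/2}$. For $\lambda>c^{1/2}$ apply Lemma \ref{dyn} to the mean of $R_\lambda$. The term $I^4$ is deterministic and at most $N^{o(1)}c$. The term $I^2$ is $O_\prec(b(\lambda)\lambda^{3/2}\Theta)=O_\prec(c^{1/2}\Theta)$. The means of $I^1,I^5,I^6$ are $O_\prec(1)$. So
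\begin{equation}\label{mean}
\hat S(0)=\mathsf s(t)+O_\prec\big(c^{1/2}(1+\Theta)\big).
\end{equation}

\emph{The cubic term.} Write $S_{\lambda'}$ as $\Delta_{\lambda'}$ applied to a sum of products $g_\alpha g_\beta$ with $\alpha\ge\beta$. Only $\alpha\gtrsim\lambda$ contribute, and either $\alpha\sim\lambda$ or $\alpha\sim\beta$. In case (L) the velocities of $g_\alpha$ and $g_\beta$ are different. We regard $\Delta_{\lambda'}$ as an average over translations and apply Lemma \ref{dyn} to $g_\lambda g_\alpha g_\beta$. We estimate $b(\lambda)[I^j]_\mu$ for each $j$.

The terms $I^1$ and $I^6$ contribute $O_\prec(\mu^{3/2}\lambda^{-1})$ and $O_\prec(\lambda^{-1/2})$.

In $I^4$ at most one block remains, and it survives $[\cdot]_\mu$ only if its frequency is $O(\mu)$. So it is $g_\beta$ with $\beta\lesssim\mu$. Then $\alpha\sim\lambda$ and $a_J\lesssim\lambda$. The coefficient of this block in \eqref{drift} does not depend on $\beta$, and the sum over $\beta$ has the form \eqref{lin}. It is $O_\prec(\mu^{1/2})$.

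The term $I^5$ consists of three kinds of terms:
\begin{equation}\label{five}
\langle g_\gamma g_\lambda\rangle_1,\qquad\langle g_\gamma g_{\alpha'}\rangle_{\lambda^3/(c\alpha^2)}\quad(\alpha'\in\{\alpha,\beta\}),\qquad\langle g_\gamma\rangle_{\lambda^3\alpha/N^3},
\end{equation}
with $\gamma\lesssim\alpha$. The first comes from $J=\{\alpha,\beta\}$, the second from the two pairs which contain $\lambda$, and the third from $|J|=3$. In the first only $\gamma\sim\lambda$ contributes. After applying $[\cdot]_\mu$ they are $O_\prec(\lambda)$, $O_\prec(\lambda^2/c)$ and $O_\prec(\lambda^2\mu^{1/2}/c^2)$. So $I^5$ contributes $O_\prec(1)$.

If $\alpha\le A^2\lambda$, then $I^2\prec\lambda\Theta$, and $I^3\prec\lambda(1+\Theta)$ by \eqref{mean}. If $\alpha>A^2\lambda$, then $\beta\sim\alpha$ and $I^3=0$. In that case $[I^2]_\mu$ consists of terms
\begin{equation}\label{far}
\big\langle[S_\lambda\,[g_\alpha g_\beta]_{C\lambda}]_\mu\big\rangle_{b(\alpha)},\qquad\big\langle[g_\lambda\,[g_\alpha S_\beta]_{C\lambda}]_\mu\big\rangle_{b(\alpha)},
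\end{equation}
and the second with $\alpha,\beta$ exchanged. The inner projections can be inserted because the first factor has frequency of order $\lambda\ge A\mu$. These terms are $O_\prec(s_2(\lambda))$ and $O_\prec(\lambda^{1/2}s_3(C\lambda))$, so both are $O_\prec(\lambda\Theta)$.

\emph{Conclusion.} We have proved \eqref{cub1} with an additional error $O_\prec(\Theta)$. Hence $s_3(\mu)\prec\mu^{1/2}+\Theta$. With \eqref{r2} this gives
$$\Theta\lesssim N^{C\delta}\big(1+\lambda_*^{-1/2}\Theta\big),$$
where $C$ does not depend on $C_1$. Choose $C_1=2C+1$, and $\delta$ so small that $A\lambda_*\le c^{1/2}$. Then $\Theta\prec1$ and $\lambda_*\prec1$. The lemma follows from \eqref{r2} and \eqref{mean}.
\end{proof}

\subsection{The quartic terms and an improved cubic bound}

\begin{lemma}\label{quart}
For products of blocks of frequency at most $\Lambda$, and $\mu\le\Lambda$,
\begin{equation}\label{weak}
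[g_{\nu_1}g_{\nu_2}]_\mu\prec(\mu\Lambda)^{1/2},\qquad[g_{\nu_1}g_{\nu_2}g_{\nu_3}g_{\nu_4}]_\mu\prec\mu^{1/2}\Lambda^{3/2}(1+\Lambda/c).
\end{equation}
\end{lemma}

\begin{proof}
If all frequencies are at most $A\mu$, use $g_\nu\prec\nu^{1/2}$. Otherwise we may assume that $\Lambda$ is the highest frequency. We apply Lemma \ref{dyn}, together with $S^\circ_\nu\prec\nu$ and, in case (L), $\hat S(0)\prec c$.

For two blocks, $I^3$ and $[I^4]_\mu$ vanish. The terms $I^1,I^2,I^5,I^6$ give $\mu^{3/2}\Lambda^{-1/2}$, $\Lambda^{1/2}$, $\mu^{1/2}\Lambda/c$ and $1$. Since $\Lambda/c\lesssim\Lambda^{1/2}$, the first bound follows.

For four blocks, $I^1$ gives $\mu^{3/2}\Lambda^{1/2}$. The terms $I^2,I^3,I^6$ give $\Lambda^{3/2}$, and $I^5$ gives $\Lambda^{5/2}/c$. In $I^4$, the sets with $|J|=2$ give $\Lambda(\mu\Lambda)^{1/2}$ by the first bound. Those with $|J|=3$ give $\Lambda^{3/2}\mu^{1/2}$, and the term with $|J|=4$ is constant in space.
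\end{proof}

\begin{lemma}\label{second}
For $\lambda\ge\lambda_*\vee A\mu$, the error in \eqref{cub1} is $O_\prec(\mu^{3/2}\lambda^{-1/2}+\lambda^{-1/100})$.
\end{lemma}

\begin{proof}
For $\mu>\lambda^{1/3}$ this follows from \eqref{cub1}. Let $\mu\le\lambda^{1/3}$ and return to the expansion of $g_\lambda g_\alpha g_\beta$. The bounds for $I^1$ and $I^6$ are already sufficient. Using \eqref{weak} in the first two terms of \eqref{five} gives $b(\lambda)[I^5]_\mu\prec(\mu/\lambda)^{1/2}$. The term $I^3$ occurs only if $\alpha\sim\lambda$, and then $[I^3]_\mu\prec(\mu\lambda)^{1/2}$ by \eqref{weak}. It remains to show that $[I^2]_\mu\prec\lambda^{0.99}$.

\emph{The case $\alpha\le\lambda^{1.02}$.} Each term of $I^2$ is a product of two blocks of $g$ and one block $S^\circ_\nu$, all of frequency $O(\alpha)$, with mass $b(\alpha)$. Let $\Lambda=\lambda^{1.1}$. By \eqref{quad} and \eqref{cub1}, replacing $S$ by $S(g_{\le\Lambda})$ changes $S_\nu^\circ$ by $O_\prec(\alpha^{3/2}\Lambda^{-1/2}+\alpha^{1/2})$. Since $b(\alpha)\alpha\le1$, this changes $I^2$ by $O_\prec(\lambda^{0.98})$.

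What remains is an average of products of four blocks of frequency at most $\Lambda$. We have $b(\alpha)(1+\Lambda/c)\lesssim\Lambda\alpha^{-2}$. So \eqref{weak} bounds it by $\mu^{1/2}\Lambda^{5/2}\alpha^{-2}\lesssim\lambda^{1/6+3/4}$.

\emph{The case $\alpha>\lambda^{1.02}$.} We use \eqref{far}. By \eqref{weak}, its first term is
$$O_\prec\big(\alpha^{-1}\lambda(\lambda\alpha)^{1/2}\big)=O_\prec(\lambda^{0.99}).$$
In its second term insert \eqref{cub1} for $b(\alpha)[g_\alpha S_\beta]_{C\lambda}$. The error contributes $O_\prec(\lambda^2\alpha^{-1}+\lambda^{1/2})$. The linear term leaves an integral of products $[g_\lambda(t)g_\gamma(t-r)]_\mu$ with $\gamma\lesssim\lambda$, against a measure with $\int(1+\alpha\sqrt r)|\varpi_t|\le N^{o(1)}$.

By Duhamel's formula on $[t-r,t]$, \eqref{BR} and $S_\lambda\prec\lambda$,
$$\Delta_\lambda g(t)=\Delta_\lambda G_rg(t-r)+O_\prec\big(\lambda^{3/2}(\sqrt r+\alpha^{-1})+1\big).$$
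Here $\lambda^{3/2}\alpha^{-1}$ bounds the jumps in case (L). After this replacement both factors are taken at time $t-r$, and \eqref{weak} applies. The total is $O_\prec(\lambda^2\alpha^{-1}+\lambda^{1/2}+(\mu\lambda)^{1/2})=O_\prec(\lambda^{0.98})$.
\end{proof}

\subsection{The linear terms and the proof of Proposition \ref{BG}}

The first bound in \eqref{BG1} is in Lemma \ref{first}. For the rest we use the reflection $\cP$, which reverses space and all velocities:
$$(\cP g)_v(x)=g_{-v}(-x),\qquad(\cP S)_{vv_*}(x)=S_{-v,-v_*}(-x).$$
In case (G) it is $\cP g(x)=-g(-x)$ and $\cP S(x)=S(-x)$. It preserves the law of $g$ and the time $T_*$. It commutes with $G_r$, with the blocks and with the map $g\mapsto S(g)$.

\vskip.1in
\noindent\textbf{Proof of \eqref{BG2}.} By this invariance, the estimate for $\hat S(0)$ in Lemma \ref{first} also holds with the reflection of $\mathsf s$ in place of $\mathsf s$. Averaging the two estimates, we may assume that $\mathsf s$ is even. By \eqref{kin},
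$$\Pi^\perp\hat g(t,k)=\int_0^te^{-(t-t')(l(k)+c^2\cM)}\Pi^\perp\Big(\big(-ic\,s(k)\cdot V\hat g+\zeta c\,\cQ\hat S\big)dt'+d\hat m_{t'}\Big).$$
On the range of $\Pi^\perp$ the exponential is at most $e^{-\kappa c^2(t-t')/\zeta}$. So the stochastic integral is $O_\prec(1/c)$ by \eqref{BR}. For $k\ne0$ we have $\hat g(k)\prec|k|^{1/2}$ and $\hat S(k)\prec|k|$, which gives the first bound. For $k=0$ take
$$e(t)=\zeta c\int_0^te^{-(t-t')c^2\cM}\cQ\,\mathsf s(t')\,dt'.$$
The errors are time integrals and stochastic convolutions. They are therefore uniform in $t$, as explained in Section 3.2.

\vskip.1in
\noindent\textbf{Proof of the second bound in \eqref{BG1}.} Let $\lambda\ge A^2(\mu\vee\lambda_*)$. In case (L),
$$f_vf_{v_*}=1+(g_v+g_{v_*})/c+S_{vv_*}/N .$$
So in \eqref{quad} we have $[I^6]_\mu\prec\mu^{1/2}/c+\mu/N\lesssim(\mu/\lambda)^{1/2}$. Insert Lemma \ref{second} in \eqref{quad}. We obtain
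\begin{equation}\label{fin}
[R_\lambda]_\mu(t,x)=\int\varpi_t(dr,dr',dy)\big(G_{r'}[g]_\mu(t-r)\big)(x-y)+O_\prec(\mu^{3/2}\lambda^{-1/2}+\lambda^{-1/100}),
\end{equation}
with a deterministic matrix valued measure $\varpi_t$. The translations in \eqref{quad} come from kernels at scale $1/\lambda$. So Lemmas \ref{semi} and \ref{gam} and \eqref{lin} give $\int(1+\lambda|y|)|\varpi_t|\le N^{o(1)}$.

By the invariance under $\cP$, \eqref{fin} remains true when the linear term is conjugated by $\cP$. Averaging, we may assume that the linear term commutes with $\cP$. We now take the even part, and split $F=G_{r'}[g]_\mu(t-r)$ into its odd and even parts.

The part of $\varpi_t$ which maps odd vectors to even ones is odd in $y$. So on the odd part of $F$ we may replace $F(x-y)$ by $F(x-y)-F(x)$. This difference is $O_\prec(|y|\mu^{3/2})$, and the contribution is $O_\prec(\mu^{3/2}\lambda^{-1})$.

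The even part of $F$ vanishes in case (G). In case (L) it equals $(\Pi^\perp F)^+$. By \eqref{BG2} and the last bound of Lemma \ref{semi}, summed over $0<|k|\lesssim\mu$, it is $O_\prec(\mu^5/c)$. Therefore
$$[R_\lambda]_\mu^+\prec\mu^{3/2}\lambda^{-1/2}+\lambda^{-1/100}+\mu^5/c .$$
For $\mu\le\lambda<A^2(\mu\vee\lambda_*)$ the same bound follows from $R_\lambda\prec\lambda\prec\mu$. Since $S-S(g_{\le\lambda})=\sum_{\lambda'>\lambda}R_{\lambda'}$, summation completes the proof of Proposition \ref{BG}. \hfill$\Box$

\end{document}
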